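\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\eps}{\varepsilon}

\title{Null completeness does not imply completeness\\ for closed Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it We answer the question of Romero and S\'anchez whether a closed Lorentzian manifold with complete null
geodesics is geodesically complete. The answer is yes in dimension two and no in every higher dimension. On
$S^3$, on $T^3$, and on any closed manifold of dimension at least three with a fixed point free circle action,
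we construct a complete metric which is made incomplete by an arbitrarily small conformal change, and whose
Lagrangian is made incomplete by an arbitrarily small potential. On such manifolds none of timelike, null and
spacelike completeness implies another.}
\end{abstract}

\section{Introduction}\label{s:intro}

\subsection{History}

The variational theory of geodesics has a local part and a global part. The local part is the Morse index
theorem. In \cite{Du76} of 1976, J.~J.~Duistermaat proved it for convex Lagrangians with general boundary
conditions. For an indefinite metric the Morse index is infinite, and a relative index takes its place. This
theory was developed by A.~D.~Helfer \cite{He94} and by P.~Piccione and D.~V.~Tausk \cite{PT02}. In \cite{Zh06},
C.~Zhu extended it to all regular Lagrangians. His theorem compares the index form with its leading term, by
switching on the lower order terms with a parameter $s\in[0,1]$. These results were meant for use in the global
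theory of semi-Riemannian geodesics, for which see \cite{AM08,CS08}.

In the Riemannian case the global part starts from the fact that on a closed manifold all geodesics, and all
trajectories in a potential, exist for all time. The Clifton--Pohl torus shows that this fails for Lorentzian
metrics (see \cite{ON83}). Completeness of closed Lorentzian manifolds is known under additional hypotheses:
homogeneity (J.~Marsden \cite{Ma73}), constant curvature (Y.~Carri\`ere \cite{Ca89}, B.~Klingler \cite{Kl96}),
or a timelike conformal Killing field (A.~Romero and M.~S\'anchez \cite{RS95}).

Between 1963 and 1976, W.~Kundt \cite{Ku63}, R.~Geroch \cite{Ge68} and J.~K.~Beem \cite{Be76} showed by
examples that timelike, null and spacelike completeness are independent on noncompact manifolds. The closed case
looks more rigid. There the speed of an incomplete geodesic blows up while its energy stays constant, so its
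direction tends to the light cone. This suggests the following question, which goes back at least to Romero and
S\'anchez \cite{RS93,RS94} and is discussed as an open problem in the survey \cite{CS08}.

\medskip
\noindent{\bf Question.} {\it Is every null complete closed Lorentzian manifold geodesically complete? In
particular, is completeness of closed Lorentzian manifolds a conformal invariant?}
\medskip

In \cite{RS93} of 1993, Romero and S\'anchez showed that a limit of incomplete geodesics can be complete, so the
obvious limiting argument fails. In \cite{CR94} of 1994, Carri\`ere and L.~Rozoy obtained a positive answer for
generic metrics on the two-torus. In \cite{Sa97} of 1997, S\'anchez obtained a positive answer for two-tori with
a Killing field. To our knowledge the general case has remained open in every dimension.

\subsection{Set up for regular Lagrangian systems}

All manifolds are connected and all data are $C^\infty$. Let $(M,g)$ be a closed Lorentzian manifold, of
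signature $(-,+,\ldots,+)$. For $V\in C^\infty(M)$ consider the regular Lagrangian
\[
 f_V(\gamma,\dot\gamma)=\tfrac12\,g(\dot\gamma,\dot\gamma)-V(\gamma).
\]
Its {\bf trajectories} are the maximal solutions of the Euler--Lagrange equation. They conserve the {\bf energy}
$\frac12g(\dot\gamma,\dot\gamma)+V(\gamma)$. A trajectory is {\bf complete} if it is defined on $\R$, and $f_V$
is complete if all its trajectories are. The metric is {\bf timelike}, {\bf null} or {\bf spacelike complete} if
all geodesics of that type are complete. If a trajectory ends at a finite time $T$, then $\dot\gamma(t)$ leaves
every compact subset of $TM$ as $t\to T$. Since $t\mapsto\gamma(-t)$ is again a trajectory, it suffices to
consider the forward direction.

Conformal factors and potentials are related by the Jacobi--Maupertuis principle.

\begin{lemma}\label{l:jacobi}
Let $\theta\in C^\infty(M)$ and $\kappa\in\{-1,0,1\}$. The geodesics of $e^\theta g$ whose velocity has square
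$\kappa$ are reparametrizations of the trajectories of $f_V$ of energy zero, where $V=-\frac\kappa2e^\theta$.
This correspondence preserves completeness. In particular, null completeness is a conformal invariant.
\end{lemma}

\begin{proof}
Let $\hat H$ be the geodesic Hamiltonian of $e^\theta g$. The Hamiltonian of $f_V$ is
$e^\theta(\hat H-\kappa/2)$. On its zero level the two Hamiltonian vector fields differ by the factor
$e^\theta$, which is bounded above and below by positive constants.
\end{proof}

The Question thus asks whether the leading term of $f_V$ controls the lower order term in the nonlinear
equation, as it does in the linear theory of \cite{Zh06}. That theory is our motivation, but the proofs do not
use it.

\subsection{The highlights of the paper}

We settle the Question in all dimensions. The counterexamples are explicit near the region where they matter,
and they exist on simply connected manifolds. They carry a Killing field which is timelike outside a compact set
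where it is null, so they lie on the boundary of the class treated in \cite{RS95}.

The idea is as follows. The speed of a trajectory can blow up only if one coordinate $x$ comes to rest at an
inflection point of a certain function $w$, while the restoring force on both sides of that point becomes
infinite. This force has the same sign on both sides. So a bounded extra force with that sign makes it impossible
to stay at the inflection point, and a bounded extra force with the opposite sign makes it possible. We build a
force of the first kind into the metric. A conformal factor adds a bounded force which is proportional to the
energy, and which null geodesics therefore do not feel. Most of the work is to exclude all other ways of blowing
up.

In \S2 we state the results. In \S3 we construct the metrics. In \S4 we decide when they have incomplete
trajectories. In \S5 we deduce the main results and treat surfaces.

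\section{Main results}\label{s:main}

\begin{theorem}\label{t:main}
Let $M$ be a closed manifold of dimension $n\ge3$ with a circle action without fixed points. There are a
Lorentzian metric $g$ on $M$, for which the generator of the action is a causal Killing field, and functions
$\varphi,\psi\in C^\infty(M)$ with the following properties.
\begin{enumerate}
\item[{\rm(i)}] The metric $g$ is geodesically complete. Hence every metric conformal to $g$ is null complete.
\item[{\rm(ii)}] For $s>0$ the metric $e^{s\varphi}g$ is timelike complete and spacelike incomplete. For $s<0$
it is spacelike complete and timelike incomplete.
\item[{\rm(iii)}] For $s\ne0$ the metric $e^{s\psi}g$ is both timelike and spacelike incomplete, and the
Lagrangian $\frac12g(\dot\gamma,\dot\gamma)-s\psi(\gamma)$ is incomplete.
\end{enumerate}
\end{theorem}

The theorem applies to all tori $T^n$ with $n\ge3$, to all odd-dimensional spheres $S^n$ with $n\ge3$, and to all
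principal circle bundles over closed manifolds of dimension at least two.

The implications in the opposite direction fail as well.

\begin{theorem}\label{t:converse}
Let $M$ and $\varphi$ be as in Theorem \ref{t:main}. There is a null incomplete Lorentzian metric $g'$ on $M$
such that $e^{s\varphi}g'$ is timelike complete for $s>0$ and spacelike complete for $s<0$.
\end{theorem}

For surfaces the answer is the opposite one, with no genericity or symmetry assumption.

\begin{theorem}\label{t:surface}
Let $(M,g)$ be a null complete closed Lorentzian surface. Then $f_V$ is complete for every $V\in C^\infty(M)$.
In particular, $g$ is geodesically complete.
\end{theorem}

\begin{corollary}\label{c:main}
For closed Lorentzian manifolds of dimension $n$, geodesic completeness is a conformal invariant if and only if
$n=2$. For each $n\ge3$, none of timelike, null and spacelike completeness implies another.
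\end{corollary}

\begin{remark}
Our metrics in dimension $n\ge3$ are smooth but not real analytic, and we do not know whether analytic examples
exist. We also do not decide whether timelike and spacelike completeness together imply null completeness.
\end{remark}

\section{The model metrics}\label{s:model}

\subsection{Definition of the metrics}

For $x\in\R$ we write $\sigma=x^8$. Put
\[
 h(v)=\sin^6v,\qquad w(x)=1+(\sigma-1)^3,\qquad b(x)=\tfrac18\,\sigma(\sigma-1).
\]
Let $a(x)=0$ for $|x|\le2$ and $a(x)=x^6\exp(-1/(|x|-2))$ for $|x|>2$. Then $xa'\ge6a$. For $\eps\in\{0,1\}$
define
\begin{equation}\label{e:U}
 U(v,x)=a(x)+h(v)\,w(x)+\eps\,h(v)^2\,b(x).
\end{equation}

We record some elementary facts. We have $w=\sigma(\sigma^2-3\sigma+3)\ge\frac34\sigma$, and
\begin{equation}\label{e:wb}
 |b|\le\tfrac16w,\qquad xb'=\sigma(2\sigma-1),\qquad xw'=24\,\sigma(\sigma-1)^2 .
\end{equation}
The critical points of $w$ are $x=0$, where $w=0$, and $x=\pm1$, where $w=1$ and $xb'=1$. Moreover
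\begin{equation}\label{e:6w}
 6w-xw'=6\sigma(-3\sigma^2+5\sigma-1)=6-6(\sigma-1)^2(3\sigma+1).
\end{equation}
So $6w-xw'\le6$ everywhere. If $w\le\frac15$, then $\sigma\le\frac15$ and $6w-xw'\le0$. From (\ref{e:wb}) and
$0\le h\le1$ we get
\begin{equation}\label{e:Uv}
 U\ge a+\tfrac56hw\ge0,\qquad U_v=h'\cdot(w+2\eps hb),\qquad \tfrac23w\le w+2\eps hb\le\tfrac43w .
\end{equation}

Let $N$ be a point if $n=3$ and the round sphere $S^{n-3}$ if $n\ge4$. On
\[
 {\cal U}=S^1_u\times S^1_v\times(-4,4)_x\times N,\qquad S^1=\R/2\pi\Z,
\]
consider the Lorentzian metric
\begin{equation}\label{e:metric}
 g_\eps=2\,du\,dv-2U(v,x)\,du^2+dx^2+g_N .
\end{equation}
It is a Walker metric \cite{Wa50}, and its slices $x={\rm const}$ are tori of the kind studied in
\cite{RS94,Sa97}. The field $K=\partial_u$ is Killing, with $g_\eps(K,K)=-2U$. So $K$ is causal, and it is
timelike where $|x|>2$.

\begin{lemma}\label{l:extend}
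Let $M$ be as in Theorem \ref{t:main}. Then ${\cal U}$ embeds in $M$ so that $K$ is a constant multiple of the
generator of the action. The restriction of $g_\eps$ to $\{|x|\le3\}$ extends to an invariant Lorentzian metric
on $M$ for which $K$ is timelike outside $\{|x|\le2\}$.
\end{lemma}

\begin{proof}
We may assume that the action is effective. Then it has a free orbit, which has an invariant neighbourhood
$S^1\times\R^{n-1}$. The manifold $S^1\times N$ embeds in $\R^{n-1}$ as a two-sided hypersurface. A collar of it
gives the embedding of ${\cal U}$.

On an invariant open set, the map $g\mapsto g-2K^\flat\otimes K^\flat/g(K,K)$, where $K^\flat=g(K,\cdot)$, is a
bijection from the invariant Lorentzian metrics with $K$ timelike to the invariant Riemannian metrics. Apply it
to $g_\eps$ on $\{2<|x|<4\}$. Using an invariant partition of unity, extend the result from $\{2<|x|\le3\}$ to an
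invariant Riemannian metric on $M\setminus\{|x|\le2\}$. Then apply the inverse map.
\end{proof}

The extension is again denoted by $g_\eps$.

\subsection{The equations of motion}

\begin{definition}
A function $V\in C^\infty(M)$ is {\bf admissible} if it is invariant under the circle action and depends only on
$(v,x)$ in the region $\{|x|\le3\}$.
\end{definition}

Let $V$ be admissible. Along a trajectory of $f_V$ the {\bf momentum} $m=-g_\eps(\dot\gamma,K)$ is constant. In
$\{|x|\le3\}$ the component in $N$ is a geodesic, so it has constant speed. With $p=\dot u$ and $\xi=\dot x$, the
other equations are
\begin{equation}\label{e:motion}
 \dot v=2Up-m,\qquad \dot p=-U_v\,p^2-V_v,\qquad \dot\xi=-U_x\,p^2-V_x .
\end{equation}
Conservation of energy reads
\begin{equation}\label{e:energy}
 Up^2+\tfrac12\xi^2=mp+G,\qquad G={\rm const}-V(v,x).
\end{equation}

The metric (\ref{e:metric}) is invariant under the three maps
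\begin{equation}\label{e:sym}
 (u,v)\mapsto(-u,-v),\qquad v\mapsto v+\pi,\qquad x\mapsto-x .
\end{equation}
The first reverses the sign of $m$, and the other two preserve $m$. All three preserve the vector field
$x\partial_x$ and the set
\[
 \Sigma=\{(v,x);\ v\in\{0,\pi\},\ x=\pm1\}.
\]
Completeness is governed by the derivative of $V$ at these four points.

\begin{proposition}\label{p:criterion}
Let $V$ be admissible, and consider the Lagrangian $f_V$ of the metric $g_\eps$.
\begin{enumerate}
\item[{\rm(i)}] If a trajectory with momentum $m$ is incomplete, then $m\ne0$ and $\eps m^2+xV_x\le0$ at some
point of $\Sigma$.
\item[{\rm(ii)}] If $m>0$ and $\eps m^2+xV_x<0$ at some point of $\Sigma$, then every energy level contains an
incomplete trajectory with momentum $m$.
\end{enumerate}
\end{proposition}

\section{Incomplete trajectories}\label{s:incomplete}

In this section we prove Proposition \ref{p:criterion}. In \S\ref{ss:norm}--\S\ref{ss:necessary}, $\gamma$ is a
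trajectory which ends at a time $T<\infty$. We put $\tau=T-t$. The symbols $O$ and $o$ refer to the limit
$t\to T$, and ``late'' means sufficiently close to $T$. The letters $C$ and $c$ denote positive constants which
may depend on $\gamma$.

\subsection{Normalization}\label{ss:norm}

\begin{lemma}\label{l:norm}
At late times $\gamma$ lies in $\{|x|<3\}$. Moreover $m\ne0$, $mp\to+\infty$, and $v$ converges to $0$ or $\pi$.
\end{lemma}

\begin{proof}
On the compact set $M\setminus\{|x|<3\}$ the field $K$ is timelike. There the square of the Riemannian norm of
$\dot\gamma$ from the proof of Lemma \ref{l:extend} is $g_\eps(\dot\gamma,\dot\gamma)-2m^2/g_\eps(K,K)$, which is
bounded. This is the argument of \cite{RS95}. Since $\dot\gamma$ leaves every compact set, $\gamma$ lies in
$\{|x|<3\}$ at late times. By (\ref{e:motion}) and (\ref{e:energy}), a bound on $p$ gives a bound on
$\dot\gamma$. Hence $|p|\to\infty$.

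Suppose that $m=0$. Then $Up^2$ is bounded. Since $|h'|\le6\sqrt h$ and $w$ is bounded on $\{|x|\le3\}$,
(\ref{e:Uv}) gives $|U_v|\le C\sqrt U$. So $|\dot p|\le C(|p|+1)$, which contradicts $|p|\to\infty$ in finite
time. Hence $m\ne0$.

Now (\ref{e:energy}) shows that $mp\to+\infty$ and that $Up$ is bounded. So $\dot v$ is bounded, and $v$ has a
limit $v_*$. If $h(v_*)\ne0$, then $|U_v|\le CU$ at late times by (\ref{e:Uv}). This again gives
$|\dot p|\le C(|p|+1)$. Hence $h(v_*)=0$.
\end{proof}

By the symmetries (\ref{e:sym}) we may assume that $m>0$ and $v\to0$. The curve $t\mapsto\gamma(t/m)$ is a
trajectory with momentum $1$ for the potential $V/m^2$. So it suffices to prove Proposition \ref{p:criterion}(i)
when
\[
 m=1,\qquad p\to+\infty,\qquad v\to0 .
\]
We regard $v$ as a small real number, and we put
\[
 k=\frac{\xi^2}{2p},\qquad q=h(v)\,p .
\]
Equations (\ref{e:motion}) and (\ref{e:energy}) give
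\begin{equation}\label{e:basic}
 Up+k=1+O(1/p),\qquad \dot v=1-2k+O(1/p).
\end{equation}
Hence, at late times,
\begin{equation}\label{e:bounds}
 |v|\le C\tau,\qquad |\xi|\le C\sqrt p,\qquad qw\le2 .
\end{equation}
In particular $q\ge\frac1{10}$ implies $w\le20$. This implies $|x|<2$, and so $a(x)=0$.

\subsection{The rate of blow-up}

We first show that $v$ decreases, up to a small error, when $q$ is small or large.

\begin{lemma}\label{l:F}
Let $F=v+\dfrac{x\xi}{4p}$. Then $|F-v|\le Cp^{-1/2}$. At late times at which $q\le\frac14$ or $q\ge10$, we have
$\dot F<0$.
\end{lemma}

\begin{proof}
The first claim follows from (\ref{e:bounds}). By (\ref{e:motion}),
\[
 \dot F=2Up-1+\tfrac12k-\tfrac14\,xU_x\,p+\tfrac14\,x\xi U_v+o(1).
\]
We have $|U_v|\le Cv^2\sqrt{hw}\le Cv^2p^{-1/2}$, so $x\xi U_v=o(1)$. Substituting $k=1-Up+o(1)$, we get
\[
 \dot F=-\tfrac12+\tfrac14\,p\,(6U-xU_x)+o(1).
\]
Now $6a-xa'\le0$. Also $ph^2|6b-xb'|\le Ch\,qw=o(1)$ by (\ref{e:wb}). Therefore
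\[
 \dot F\le-\tfrac12+\tfrac14\,q\,(6w-xw')+o(1).
\]
If $q\le\frac14$, the right side is at most $-\frac18+o(1)$ by (\ref{e:6w}). If $q\ge10$, then $w\le\frac15$, so
$6w-xw'\le0$.
\end{proof}

\begin{lemma}\label{l:q}
The function $q$ has a limit $q_*\in(0,\infty)$. Moreover
\begin{equation}\label{e:rate}
 v=-(1+o(1))\,\tau,\qquad p=(q_*+o(1))\,\tau^{-6},\qquad \int^T\frac k\tau\,dt<\infty,
\end{equation}
and $q\le q_*+C\tau^6$.
\end{lemma}

\begin{proof}
We divide the proof into four steps.

{\bf Step 1.} {\it There are arbitrarily late times at which $v<0$ and $q\ge\frac14$.}

Suppose not. By Lemma \ref{l:F}, $F$ then decreases at all late times at which $v<0$. Let $t_0$ be such a time.
Let $t_1$ be the next zero of $v$, or $t_1=T$ if there is none. In the latter case put $F(T)=0$, which is the
limit of $F$. On $[t_0,t_1)$ we have $U_v\le0$ by (\ref{e:Uv}). So $\dot p\ge-C$ and $p\ge p(t_0)/2$ there. Hence
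\[
 v(t_0)\ge F(t_0)-Cp(t_0)^{-1/2}\ge F(t_1)-Cp(t_0)^{-1/2}\ge-C'p(t_0)^{-1/2}.
\]
At late times with $v<0$ we therefore have $\dot p\le C|v|^5p^2+C\le C''$. At late times with $v\ge0$ we have
$U_v\ge0$, and so $\dot p\le C$. This contradicts $p\to\infty$.

{\bf Step 2.} {\it At all late times $v<0$, and $q$ has a limit $q_*\in(0,\infty]$.}

By (\ref{e:energy}) we have $p\dot v=Up^2-\frac12\xi^2+G$. With (\ref{e:U}) and (\ref{e:motion}) this gives
\[
 \dot q=h'p\dot v+h\dot p=h'\cdot\bigl(ap^2-\eps q^2b+G-\tfrac12\xi^2\bigr)-hV_v .
\]
Suppose that $v<0$ and $q\ge\frac1{10}$. Then $a=0$, and $qb$ is bounded by (\ref{e:wb}) and (\ref{e:bounds}).
Since $h'/h=6\cot v$, we obtain
\begin{equation}\label{e:logq}
 \frac d{dt}\log q=6\,|\cot v|\,k+O(\tau^5).
\end{equation}
Start at a late time given by Step 1. By (\ref{e:logq}), $q$ cannot fall to $\frac1{10}$ while $v<0$. Also $v$
cannot reach $0$ before $T$ while $q\ge\frac1{10}$, because $q=0$ when $v=0$. So $v<0$ and $q>\frac1{10}$ up to
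time $T$, and (\ref{e:logq}) holds throughout. Its first term is nonnegative and its second term is integrable.
Hence $q$ has a limit $q_*\ge\frac1{10}$, possibly infinite.

{\bf Step 3.} {\it The limit $q_*$ is finite.}

Otherwise $\dot F<0$ at all late times by Lemma \ref{l:F}. Also $|F-v|\le C(h/q)^{1/2}\le C|v|^3$, so $F<0$.
This is incompatible with $F\to0$.

{\bf Step 4.} Integrating (\ref{e:logq}) up to $T$ gives $q\le q_*+C\tau^6$ and $\int^Tk\,|v|^{-1}dt<\infty$.
Since $|v|\le C\tau$, it follows that $\int_t^Tk\,dt=o(\tau)$. Then (\ref{e:basic}) gives $v=-(1+o(1))\tau$, and
(\ref{e:rate}) follows.
\end{proof}

From now on $a(x)=0$ at all late times. So
\begin{equation}\label{e:xi}
 \dot\xi=-qp\,w'(x)-\eps q^2b'(x)-V_x .
\end{equation}

\subsection{Convergence to an inflection point}

\begin{lemma}\label{l:qone}
We have $q_*=1$, and there are times $t_j\to T$ with $\sigma(t_j)\to1$.
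\end{lemma}

\begin{proof}
Let $\Theta=w'(x)\,\xi/(p\tau)$. By (\ref{e:bounds}) and (\ref{e:rate}) we have $\Theta=O(\tau^2)$ and
$\dot p/p=O(1/\tau)$. Using (\ref{e:xi}), we get
\[
 \dot\Theta=\frac{2w''k}\tau+\frac{w'\dot\xi}{p\tau}+\Theta\Bigl(\frac1\tau-\frac{\dot p}p\Bigr)
 =-\frac{q\,w'^2}\tau+O\Bigl(\frac k\tau\Bigr)+O(\tau).
\]
Hence $\int^T(k+w'^2)\,\tau^{-1}dt<\infty$. Since $\int^T\tau^{-1}dt=\infty$, there are times $t_j\to T$ along
which $k\to0$ and $w'(x)\to0$. We may assume that $x(t_j)$ has a limit $x_*$. Then $w'(x_*)=0$, and
(\ref{e:basic}) gives $q_*w(x_*)=1$. So $x_*=\pm1$ and $q_*=1$.
\end{proof}

It remains possible that $x$ leaves the inflection point infinitely often. The next lemma excludes this.

\begin{lemma}\label{l:x}
The coordinate $x$ converges to $1$ or to $-1$.
\end{lemma}

\begin{proof}
If $\xi$ has no zeros at late times, then $x$ is eventually monotone, and the claim follows from Lemma
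\ref{l:qone}. So assume that the zeros of $\xi$ accumulate at $T$.

Put $Z=p-hp^2=p(1-q)$. Lemmas \ref{l:q} and \ref{l:qone} give $q\le1+C\tau^6$, and therefore $Z\ge-C$. By
(\ref{e:energy}),
\[
 Z=\tfrac12\xi^2+qp\,(w-1)+O(1).
\]
By (\ref{e:motion}) and the identity $Up=q(w+\eps hb)$,
\begin{align*}
 \dot Z&=(1-2q)\,\dot p-h'p^2\,\dot v\\
 &=-h'p^2\bigl[(1-2q)(w+2\eps hb)+2Up-1\bigr]+O(1)\\
 &=-h'p^2\bigl[w-1+2\eps hb\,(1-q)\bigr]+O(1).
\end{align*}
Since $-h'p^2=6|\cot v|\,qp=(6+o(1))\,p/\tau$, this gives
\[
 \tau\dot Z=(6+o(1))\,p\,(w-1)+O(1).
\]
Now let $L=\tau Z+\frac14x\xi$. Using (\ref{e:xi}), $w-1=(\sigma-1)^3$ and (\ref{e:wb}), we find at late times
\begin{align*}
 \dot L&=\tau\dot Z-Z+\tfrac14\xi^2-\tfrac14\,qp\,xw'+O(1)\\
 &=-\tfrac14\xi^2+p\,(\sigma-1)^2\bigl[(5+o(1))(\sigma-1)-(6+o(1))\,\sigma\bigr]+O(1)\\
 &\le-p\,(\sigma-1)^2+C .
\end{align*}
At the zeros of $\xi$ we have $L\ge-C\tau$. Integrating up to these zeros, we obtain
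\begin{equation}\label{e:int}
 \int^Tp\,(\sigma-1)^2\,dt<\infty .
\end{equation}

Suppose that $\sigma$ does not converge to $1$. By Lemma \ref{l:qone} there are then $\delta>0$ and infinitely
many disjoint late intervals on which $|\sigma-1|$ passes from $\delta$ to $2\delta$ and stays at least $\delta$.
Since $|\dot\sigma|\le C\sqrt p\le Cp$, each of them contributes at least $c\delta^3$ to (\ref{e:int}). This is a
contradiction. So $\sigma\to1$, and the lemma follows by continuity of $x$.
\end{proof}

\subsection{Proof of Proposition \ref{p:criterion}(i)}\label{ss:necessary}

By Lemma \ref{l:x} and the symmetry $x\mapsto-x$, we may assume that $z:=x-1$ tends to $0$. We must show that
$\eps+V_x(0,1)\le0$. Suppose instead that $\eps+V_x(0,1)=2\delta>0$.

Near $x=1$ we have $w'\ge cz^2$. Also $b'(1)=1$ and $q\to1$. So (\ref{e:rate}) and (\ref{e:xi}) give, at late
times,
\begin{equation}\label{e:final}
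 \ddot z\le-\delta-c\,\tau^{-6}z^2 .
\end{equation}
Thus $\dot z$ decreases to a limit $\ell\in[-\infty,\infty)$. If $\ell\ne0$, then $|z|\ge c\tau$ at late times,
because $z\to0$. If $\ell=0$, then $\dot z\ge\delta\tau$, and so $z\le-\delta\tau^2/2$. In both cases
$|z|\ge c\tau^2$ at late times.

Inserting this in (\ref{e:final}) gives $\ddot z\le-c\tau^{-2}$. Hence $\dot z\le C-c/\tau$ and $z\to-\infty$.
This contradicts $z\to0$. \qed

\subsection{Proof of Proposition \ref{p:criterion}(ii)}

We use a shooting argument in the manner of Wa\.zewski \cite{Wz47}. By the symmetries (\ref{e:sym}) we may assume
that
\[
 \delta:=-\eps m^2-V_x(0,1)>0 .
\]
Fix the energy, and take the component in $N$ to be constant. This determines $G$. Put $z=x-1$, and note that
$w'(x)=(A+O(z))\,z^2$ with $A=1536$. Define $B>0$ by $Am^2B^2=2\delta$.

For small $v_0<0$ let ${\cal D}$ be the part of the level (\ref{e:energy}) given by
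\[
 v_0\le v<0,\qquad Bv^3\le z\le0,\qquad |\xi|\le1,\qquad
 p=\frac{m+\sqrt{m^2+4UR}}{2U},
\]
where $R=G-\frac12\xi^2$. In the rest of this proof, $o(1)$ denotes a quantity which tends to zero uniformly on
${\cal D}$ as $v_0\to0$. On ${\cal D}$ we have $U=(1+o(1))\,v^6$. Therefore
\[
 hp=m+o(1),\qquad \dot v=\sqrt{m^2+4UR}=m+o(1).
\]
The equation (\ref{e:motion}) for $\xi$ becomes
\begin{equation}\label{e:shoot}
 \ddot z=-\frac{(hp)^2}h\,w'-\eps(hp)^2b'-V_x=\delta-2\delta\Bigl(\frac z{Bv^3}\Bigr)^2+o(1).
\end{equation}
In particular $\dot R$ is bounded. Also $\dot U=o(1)$, and so $\ddot v=o(1)$. Hence the function $y=z-Bv^3$
satisfies $\ddot y=\ddot z+o(1)$.

Fix $v_0$ so close to $0$ that the following hold on ${\cal D}$:
\begin{itemize}
\item $\dot v\ge m/2$, $|\ddot z|\le2\delta$, and $4\delta|v_0|/m<1$;
\item $\ddot z>0$ on the upper face $\{z=0\}$;
\item $\ddot y<0$ on the lower face $\{y=0\}$.
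\end{itemize}
Consider the trajectories which start in ${\cal D}$ at $u=0$, $v=v_0$, $\xi=0$ and $z=\zeta\in[Bv_0^3,0]$. They
spend time at most $2|v_0|/m$ in ${\cal D}$, and during this time $|\xi|<1$. So they can leave ${\cal D}$ with
$v<0$ only through the upper or the lower face.

A trajectory which reaches the upper face from inside has $\dot z\ge0$ and $\ddot z>0$ there, so $z>0$
immediately afterwards. In the same way, a trajectory which reaches the lower face from inside has $y<0$
immediately afterwards. For $\zeta=0$ the trajectory leaves at once through the upper face. For $\zeta=Bv_0^3$ we
have $\dot y=-3Bv_0^2\dot v<0$ initially, so it leaves at once through the lower face.

By continuous dependence on initial data, the sets of $\zeta$ for which the first exit is through the upper face,
respectively the lower face, are therefore disjoint, nonempty and open in $[Bv_0^3,0]$. They cannot cover this
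interval. For some $\zeta$ the trajectory thus stays in ${\cal D}$ until $v\to0$, which happens in finite time.
Along it $\dot u=p\ge m/(2U)\to\infty$. So it is incomplete. \qed

\section{Proof of the main results}\label{s:proof}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:converse}}

Using a cutoff function of $x$, choose admissible functions $\varphi$ and $\psi$ with $\varphi=x^2$ and $\psi=x$
on $\{|x|\le3\}$. On $\Sigma$ we have $x\varphi_x=2$, while $x\psi_x$ takes both values $\pm1$.

Let $\theta$ be admissible. By Lemma \ref{l:jacobi}, the timelike geodesics of $e^\theta g_\eps$ correspond to
the trajectories of energy zero for $V=\frac12e^\theta$. The spacelike ones correspond to those for
$V=-\frac12e^\theta$. Both potentials are admissible, and $xV_x$ has the sign of $x\theta_x$ in the first case
and the opposite sign in the second.

\medskip
\noindent{\bf Proof of Theorem \ref{t:main}.} Take $g=g_1$, that is, $\eps=1$. By Proposition
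\ref{p:criterion}(i), $f_V$ is complete if $xV_x\ge0$ at all points of $\Sigma$. If $xV_x<0$ at some point of
$\Sigma$, then Proposition \ref{p:criterion}(ii) applies for small $m>0$ and gives an incomplete trajectory of
energy zero. Consequently, for every admissible $\theta$,
\begin{align*}
 e^\theta g\ \hbox{is timelike complete}\quad&\Longleftrightarrow\quad x\theta_x\ge0\ \hbox{on}\ \Sigma,\\
 e^\theta g\ \hbox{is spacelike complete}\quad&\Longleftrightarrow\quad x\theta_x\le0\ \hbox{on}\ \Sigma.
\end{align*}
The choice $V=0$, together with Lemma \ref{l:jacobi}, gives (i). The choice $\theta=s\varphi$ gives (ii). The
choices $\theta=s\psi$ and $V=s\psi$ give (iii). \qed

\medskip
\noindent{\bf Proof of Theorem \ref{t:converse}.} Take $g'=g_0$, that is, $\eps=0$. For $V=0$ and $m=1$, the
functions
\[
 x=1,\qquad \xi=0,\qquad v=t,\qquad p=1/h(t),\qquad -1\le t<0,
\]
solve (\ref{e:motion}) and satisfy $Up^2=p$. With a constant component in $N$ they define a null geodesic, which
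is incomplete because $p\to\infty$. If $s>0$ and $V=\frac12e^{s\varphi}$, or if $s<0$ and
$V=-\frac12e^{s\varphi}$, then $xV_x>0$ on $\Sigma$. In both cases $f_V$ is complete by Proposition
\ref{p:criterion}(i). \qed

\begin{remark}
Take $M=T^3$ and multiply $g$ by a flat torus of any signature. For potentials which depend only on the first
factor, the equations of motion split. So (i)--(iii) of Theorem \ref{t:main} hold on $T^n$, $n\ge3$, in every
indefinite signature.
\end{remark}

\subsection{Proof of Theorem \ref{t:surface} and Corollary \ref{c:main}}

On a surface, the factor by which the speed of a null geodesic grows is the inverse of the transverse derivative
of its null foliation. This allows a distortion argument of the type introduced by A.~J.~Schwartz \cite{Sc63}.

\medskip
\noindent{\bf Proof of Theorem \ref{t:surface}.} After passing to a finite cover, there are null vector fields
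$X,Y$ with $g(X,Y)=1$. Then $\nabla X=\omega\otimes X$ and $\nabla Y=-\omega\otimes Y$ for a one-form $\omega$.
Put $\alpha=\omega(X)$ and $\beta=\omega(Y)$. Then $[X,Y]=-\beta X-\alpha Y$.

Suppose that a trajectory $\gamma$ of $f_V$ ends at a time $T<\infty$. We shall find an incomplete null geodesic.

{\bf Step 1.} Write $\dot\gamma=AX+BY$. The product $AB$ is bounded by conservation of energy, and
$|A|+|B|\to\infty$. By continuity, one of $|A|,|B|$ tends to infinity. After exchanging $X$ and $Y$ or changing
both their signs, we have $A\to+\infty$. The equation for $A$ is
\[
 \dot A=-A(A\alpha+B\beta)-Y(V).
\]
Put $\lambda=1/A$, and use the parameter $r$ with $dr=A\,dt$. Since $B=O(\lambda)$, we get
\begin{equation}\label{e:pseudo}
 \frac{d\gamma}{dr}=X+O(\lambda^2)\,Y,\qquad \frac{d\log\lambda}{dr}=\alpha(\gamma)+O(\lambda^2).
\end{equation}
As $\log\lambda\to-\infty$ with bounded derivative, $r$ tends to $\infty$. Since $\lambda\,dr=dt$, we have
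\begin{equation}\label{e:lambda}
 \int^\infty\lambda\,dr<\infty .
\end{equation}

{\bf Step 2.} Let $\Phi_y$ be the flow of $Y$. Uniformly on $M$,
\[
 (\Phi_y)_*X=X+y\,[X,Y]+O(y^2).
\]
For a small function $y(r)$ put $\eta(r)=\Phi_{y(r)}(\gamma(r))$. By (\ref{e:pseudo}),
\[
 \frac{d\eta}{dr}=(1+O(y))\,X+\Bigl(\frac{dy}{dr}-\alpha(\gamma)\,y+O(y^2+\lambda^2)\Bigr)Y .
\]
The vanishing of the coefficient of $Y$ is an ordinary differential equation for $y$. By (\ref{e:pseudo}), the
quotient $z=y/\lambda$ then satisfies $|dz/dr|\le C\lambda$ as long as $|z|\le1$. Choose $r_0$ so large that
$C\int_{r_0}^\infty\lambda\,dr<1$, and solve the equation with $y(r_0)=0$. The solution exists for all
$r\ge r_0$, and $|y|\le\lambda$. Thus
\[
 \frac{d\eta}{dr}=\rho X,\qquad \rho=1+O(\lambda),\qquad \alpha(\eta)=\alpha(\gamma)+O(\lambda).
\]

{\bf Step 3.} Define $\mu>0$ by $\mu(r_0)=1$ and $d\log\mu/dr=\rho\,\alpha(\eta)$. Then $X/\mu$ is parallel along
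$\eta$. So $\eta$ is a reparametrized null geodesic, with velocity $X/\mu$ and affine parameter
$\int\rho\mu\,dr$. By (\ref{e:pseudo}) and Step 2,
\[
 \frac d{dr}\log\frac\mu\lambda=O(\lambda).
\]
By (\ref{e:lambda}), $\mu/\lambda$ is therefore bounded. Hence $\int^\infty\rho\mu\,dr<\infty$ and $\mu\to0$. The
velocity of this null geodesic blows up in finite affine time, contrary to the hypothesis. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{c:main}.} For $n=2$, Theorem \ref{t:surface} shows that completeness is
equivalent to null completeness, which is a conformal invariant by Lemma \ref{l:jacobi}.

For $n\ge3$ take $M=T^n$. By Theorem \ref{t:main}, completeness is not a conformal invariant, null completeness
implies neither of the other two notions, and these two do not imply each other. By Theorem \ref{t:converse} and
Lemma \ref{l:jacobi}, neither of them implies null completeness. \qed

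\end{document}
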